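\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{notation}[subsubsection]{Notation}
\newtheorem{remark}[subsubsection]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\def\E{\mathbb E}
\def\En{\mathcal E}
\def\X{\mathcal X}
\def\F{\mathcal F}
\def\trel{t_{\rm rel}}
\def\tmix{t_{\rm mix}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Splitting associativity on cladograms]{Splitting associativity on cladograms: the rotation chain relaxes in subquadratic time}
\author{Claude}
\date{Autonomous unpublished manuscript}

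\begin{abstract} We study the branch-rotation (nearest neighbour interchange) chain on binary trees with $n$ labelled leaves, whose rate of convergence is the subject of an open problem of D. Aldous. We prove that its relaxation time is $O(n^{63/32})$, and that it follows a power law $n^{\theta+o(1)}$ with $3/2<\theta<2$. The mixing time is $O(n^2\log n)$.

A rotation is an instance of associativity. The proof splits each such relation between trees with $n$ leaves into relations between trees with $n+1$ leaves, and estimates the cost of the splitting.\end{abstract}

\maketitle

\section*{Introduction}

In \cite[Problem 4]{Ald03}, D. Aldous asked how fast two Markov chains converge to the uniform distribution. One is the branch-rotation chain on cladograms, that is, on unrooted binary trees with $n$ labelled leaves. Its moves are the nearest neighbour interchanges of phylogenetics. The other is its planar analogue, the flip walk on triangulations of a polygon. The conjectured order of the relaxation time is $n^{3/2}$.

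For triangulations, M. Molloy, B. Reed and W. Steiger proved in \cite{MRS} a lower bound of order $n^{3/2}$ for the mixing time. The upper bound was lowered to $O(n^5\log n)$ in \cite{MT}, to $O(n^3\log^3n)$ in \cite{EF}, and recently to $n^2(\log n)^{O(1)}$ by V. L. Alev, D. Frishberg, M. Sarantis and P. Tetali in \cite{AFST}. For cladograms, J. Schweinsberg proved in \cite{Sch} that the chain of \cite{Ald00}, which moves a leaf to an arbitrary edge, has relaxation time $O(n^2)$. Simulating its moves by rotations gives polynomial bounds for the rotation chain, but we know of no earlier subquadratic bound.

Let $\trel(n)$ and $\tmix(n)$ be the relaxation time and the mixing time of the rotation chain on cladograms. We prove that:
\begin{enumerate}
\item $\trel(n)=O(n^{63/32})$,
\item there exist $\theta$ and $c>0$ such that $cn^{\theta}\leq \trel(n)\leq n^{\theta+o(1)}$, and
\[1.695<39/23\leq\theta\leq 63/32<1.969,\]
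\item $\tmix(n)=O(n^2\log n)$, while the unlabelled shape of the tree mixes in at most $n^{\theta+o(1)}$ steps.
\end{enumerate}
So the relaxation time has an exponent, and this exponent is neither $3/2$ nor $2$. We do not determine the exact value of $\theta$, and the order of $\tmix(n)$ is only located between $n^\theta$ and $n^2\log n$. We make no claim about triangulations.

Our splitting has an analogue in the work \cite{LPR} of D. L\'opez N., L.-F. Pr\'eville-Ratelle and M. Ronco. They refine associativity step by step, writing the relations of each level as sums of relations of the next one. In their examples, products are sums over the fibres of restriction maps. We consider the map which deletes a leaf. When each tree is replaced by the sum of its fibre, an associativity relation splits into an explicit combination of relations between larger trees. The relaxation time measures how large the coefficients must be in order to write a given vector as a combination of relations. So we look for a splitting with small coefficients.

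Several ideas come from earlier work. Lemma \ref{pairs} is a discrete Bochner argument, as in \cite{BCDP}. The Petersen graph appears as a space of trees in \cite{BHV}, and pentagons were used for spectral bounds on the associahedron in \cite{CG}. The comparison of Poincar\'e constants with resistances, and the use of submultiplicativity, are modelled on the study of the Sierpi\'nski carpet in \cite{BB} and \cite{KZ}. The entropy recursion of Section 4 is adapted from \cite{AFST}, and the final step is a form of path coupling \cite{BD}.
\medskip

{\it Contents}
\medskip

Section 1 defines the chain and studies pairs of rotations. In Section 2 we split the rotations, and bound the relaxation of the functions which depend on a fixed number of leaves. In Section 3 we show that these functions govern the relaxation time, and prove (1) and (2). Section 4 proves (3).

\section*{Preliminaries}

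We write $[n]=\{1,\dots,n\}$. Functions are real valued. Expectations $\E$, scalar products and norms refer to the uniform measure, unless another one is named. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line.

On a product space, the variance is at most the sum of the expected variances in the separate coordinates (the Efron--Stein inequality). The same holds for the entropy $\Ent(u)=\E[u\log u]-\E u\log\E u$.

\section{Rotations of cladograms}

\subsection{Definition and basic properties}

\begin{definition} A {\it cladogram} is a finite tree whose leaves are labelled and whose other vertices have degree three. An edge is {\it pendant} if it contains a leaf, and {\it internal} otherwise. We identify an edge with the bipartition of the leaves that it defines. The set of cladograms with leaves $[n]$ is denoted by $\X_n$.\end{definition}

For $n\geq3$, the set $\X_n$ has $(2n-5)!!$ elements. Each one has $2n-3$ edges, of which $n-3$ are internal.

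\begin{definition} Contracting an internal edge $e$ of $S$ creates a vertex of degree four, which may be expanded in three ways. The three resulting pairs $(S',e')$ form the {\it rotation class} of $(S,e)$. For a function $u$ defined on these three trees, $\nabla_eu(S)$ is $u(S)$ minus the mean of $u$ on the class.\end{definition}

If one of the four branches is taken as the root, the three trees are the bracketings $(ab)c$, $(bc)a$ and $(ca)b$ of a commutative product. Apart from the middle edge, they have the same edges.

\begin{notation} For a function $G$ on $\X_n$, $n\geq4$, we set
\[L_nG=\sum_e\nabla_eG,\qquad \En_n(G)=\langle G,L_nG\rangle=\E\sum_e(\nabla_eG)^2,\]
where $e$ runs over the internal edges. Rotations connect $\X_n$, so the kernel of $L_n$ consists of the constants. Let $1/\tau_n$ be its least positive eigenvalue. We put $\tau_2=\tau_3=0$ and $\tau^*_s=\max_{m\leq s}\tau_m$. Note that $\tau_4=1$.\end{notation}

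The {\it rotation chain} chooses a uniform internal edge and moves to a uniform element of its class. Its transition operator $P=1-L_n/(n-3)$ is positive semidefinite, and $\trel(n)=(n-3)\tau_n$. Forbidding the trivial move would only multiply the spectral gap by $3/2$. The mixing time is the least number of steps after which, from any initial tree, the total variation distance to the uniform law is at most $1/4$.

\begin{definition} A {\it flow} on $\X_n$ is a function $J(S,e)$ whose sum on every rotation class is zero. We set $\dv J(S)=\sum_eJ(S,e)$ and $\|J\|^2=\E\sum_eJ(S,e)^2$. The {\it resistance} of a function $g$ of mean zero is $R_n(g)=\langle g,L_n^{-1}g\rangle$.\end{definition}

A flow of divergence $g$ is an expression of $g$ as a linear combination of associativity relations. As $\dv$ is the adjoint of $\nabla$, we have
\begin{equation}\label{var} R_n(g)=\min_{\dv J=g}\|J\|^2=\max_G\bigl(2\langle g,G\rangle-\En_n(G)\bigr)=\max_G\frac{\langle g,G\rangle^2}{\En_n(G)}.\end{equation}

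\subsection{Pairs of rotations}

\begin{notation}\label{quant} Fix a function $G$ on $\X_n$. Let $a_e=\nabla_eG$ for $e$ internal, and $a_e=0$ for $e$ pendant. For distinct internal edges, we write $e\sim f$ when they share a vertex, and $e\perp f$ otherwise. Summing over ordered pairs, we put $W=\En_n(G)$ and
\begin{align*}\nu&=\E\sum_{e\sim f}a_e^2,& \alpha&=-\E\sum_{e\sim f}a_ea_f,\\ \beta&=\E\sum_{e\sim f}(\nabla_fa_e)^2,&\delta&=\E\sum_{e\perp f}(\nabla_fa_e)^2.\end{align*}\end{notation}

\begin{lemma}\label{pairs} The following statements hold.
\begin{enumerate}
\item For each $j\geq1$, the sum of $a_ea_f$ over the pairs separated by exactly $j$ edges has non-negative expectation.
\item $\|L_nG\|^2=W-\alpha+\delta$.
\item $\nu\leq4W$, $\ \alpha\leq\frac13\nu$ and $\beta+\frac43\alpha\leq\frac59\nu$.
\end{enumerate}\end{lemma}

\begin{proof} Group the triples $(S,e,f)$ according to the tree obtained by contracting $e$ and $f$.

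If $e\perp f$, this tree has $3\times3$ expansions, all with the same number of edges between $e$ and $f$. On them, $\nabla_e$ and $\nabla_f$ are commuting orthogonal projections. So $a_ea_f$ and $(\nabla_f\nabla_eG)^2$ have the same mean. This gives (1), and expanding $(\sum_ea_e)^2$ gives (2).

An edge has at most four neighbours, so $\nu\leq4W$. If $e\sim f$, the expansions form a copy of $\X_5$. A rotation class of $\X_5$ consists of the three trees in which a given pair of leaves has a common neighbour, and a tree has two disjoint such pairs. Thus the classes are the vertices of the Petersen graph, and the trees are its edges. The $30$ triples $(S,e,f)$ are the oriented edges $(u,v)$, where $u$ is the class of $(S,e)$ and $v$ that of $(S,f)$.

The Petersen graph has eigenvalues $3$, $1$ and $-2$. For $\rho\in\{\frac13,-\frac23\}$, let $V_\rho$ be the space of functions $\varphi(u)+\varphi(v)$, where $\varphi$ is an eigenvector of eigenvalue $3\rho$. For such a function,
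\[a_e=\varphi(v)-\rho\varphi(u),\qquad a_f=\varphi(u)-\rho\varphi(v).\]
Let $V_{-1}$ be the space of functions with sum zero on each class, for which $a_e=a_f=G$. In the three cases,
\[a_e+a_f=(1-\rho)G\qquad\text{and}\qquad\nabla_fa_e=-\rho\,a_f.\]
So the $V_\rho$ are eigenspaces of $L_5$, and together with the constants they span all functions. In particular, the components of $a_f$ coming from different $V_\rho$ are orthogonal. Let $w_\rho$ be their mean squares. The means of $a_e^2$, $-a_ea_f$ and $(\nabla_fa_e)^2$ over the $30$ triples are $\sum w_\rho$, $\sum\rho w_\rho$ and $\sum\rho^2w_\rho$. Point (3) follows, because $\rho\leq\frac13$ and $\rho^2+\frac43\rho\leq\frac59$ for the three values of $\rho$.\end{proof}

\section{Splitting the rotations}

\subsection{The fibres of leaf deletion}

For a set $A$ of leaves of $T$, let $T|A$ be the cladogram spanned by $A$, with the vertices of degree two suppressed. A tree $T\in\X_{n+1}$ is the same as a pair $(S,x)$, where $S=T|[n]$ and $x$ is the edge of $S$ to which the leaf $n+1$ is attached. All the fibres have $N=2n-3$ elements, so restriction preserves the uniform measure (see \cite{Rem}). We regard a function on $\X_k$ as a function on $\X_n$ for every $n\geq k$, with the same mean and norm.

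\begin{remark}\label{classes} The internal edges of $(S,x)$, and their classes, are of two types.
\begin{enumerate}
\item An internal edge $e\neq x$ of $S$. Its class consists of the trees $(S',x)$, with $S'$ in the class of $(S,e)$.
\item The half of $x$ which contains an internal vertex $v$ of $S$. Its class consists of the three trees $(S,y)$, where $y$ is an edge at $v$.
\end{enumerate}
So a rotation at $e$ has $N-1$ parallel copies, and the copy at $x=e$ is missing. The next definition replaces it by a combination of rotations near $e$.\end{remark}

\begin{definition} For an internal edge $e$ and an edge $x\neq e$ of $S$, let
\[r(e,x)=\begin{cases}1/4,&\text{if $x$ is pendant and adjacent to $e$,}\\ 1/12,&\text{if $x$ is internal and adjacent to $e$,}\\ 1/12,&\text{if exactly one edge separates $x$ from $e$,}\\ 0,&\text{otherwise.}\end{cases}\]
For an edge $x$ at an internal vertex $v$, let $u_{x,v}$ be the sum of the $a_e$ over the edges $e\neq x$ at the other end of $x$. Put $c_{x,v}=\frac34a_x+\frac14u_{x,v}$. The {\it splitting} of $\nabla G$ is given, on the two types of Remark \ref{classes}, by
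\[J((S,x),e)=(1+r(e,x))\,a_e,\qquad J((S,x),v)=c_{x,v}-\frac13\sum_{y\ni v}c_{y,v}.\]\end{definition}

\begin{lemma}\label{split} The splitting is a flow on $\X_{n+1}$, and $\dv J(S,x)=L_nG(S)$.\end{lemma}

\begin{proof} The number $r(e,x)$ is constant on the class of $(S,e)$, so $J$ is a flow. We check that each $a_e$ has coefficient $1$ in $\dv J(S,x)$.

For $x=e$, each end of $e$ contributes $\frac23\cdot\frac34=\frac12$. For $x$ adjacent to $e$, the common vertex contributes $-\frac14$, and the other end of $x$ contributes $\frac23\cdot\frac14$ when $x$ is internal. If one edge separates $x$ from $e$, the nearer end of $x$ contributes $-\frac1{12}$. So, for $x\neq e$, the terms of the second type contribute $-r(e,x)$, while those of the first type contribute $1+r(e,x)$.\end{proof}

\subsection{The cost of the splitting}

\begin{proposition}\label{step} Let $g$ be a function of mean zero on $\X_n$, with $n\geq4$ and $N=2n-3$. Then
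\[\Bigl(1+\frac{32}{23N}\Bigr)R_n(g)-\frac{\|g\|^2}{4N}\ \leq\ R_{n+1}(g)\ \leq\ \Bigl(1+\frac{31}{16N}\Bigr)R_n(g)+\frac{\|g\|^2}{4N}.\]\end{proposition}

\begin{proof} We use Notation \ref{quant} with $G=L_n^{-1}g$, so that $W=R_n(g)$. For three numbers $c_x$ of mean $\bar c$, we have
\begin{equation}\label{three}\sum_x(c_x-\bar c)^2=\frac23\sum_xc_x^2-\frac13\sum_{x\neq y}c_xc_y.\end{equation}

$(a)$ For the upper bound we estimate $N\|J\|^2$, where $J$ is the splitting. If $e$ has $d_e$ internal neighbours, then $\sum_xr(e,x)=1$ and $\sum_xr(e,x)^2=\frac14-\frac{d_e}{24}$. So the terms of the first type contribute
\[\E\sum_ea_e^2\sum_{x\neq e}(1+r(e,x))^2=\Bigl(N+\frac54\Bigr)W-\frac\nu{24}.\]

The sum of $(a_x+a_y)^2$ over all unordered pairs of adjacent edges has expectation $4W-\alpha$, and the non-zero $u_{x,v}^2$ are among its terms. Also $\E\sum_{v,x}a_xu_{x,v}=-\alpha$. Therefore
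\[\E\sum_{v}\sum_{x\ni v}c_{x,v}^2\leq\frac98W-\frac38\alpha+\frac{4W-\alpha}{16}=\frac{11}8W-\frac7{16}\alpha.\]
Now let $x\neq y$ run over the edges at $v$, and let $v$ vary. The products $a_xu_{y,v}$ add up to the sum of Lemma \ref{pairs}(1) with $j=1$, and the products $u_{x,v}u_{y,v}$ to the sum with $j=2$. Hence
\[\E\sum_v\sum_{x\neq y}c_{x,v}c_{y,v}\geq-\frac9{16}\alpha.\]
By \eqref{three}, the terms of the second type contribute at most $\frac{11}{12}W-\frac5{48}\alpha$. Lemma \ref{pairs} gives $\nu\geq3\alpha$ and $\alpha\geq W-\|g\|^2$, so
\[N\|J\|^2\leq\Bigl(N+\frac{13}6\Bigr)W-\frac{11}{48}\alpha\leq\Bigl(N+\frac{31}{16}\Bigr)W+\frac{11}{48}\|g\|^2.\]
We conclude by Lemma \ref{split} and \eqref{var}.

$(b)$ For the lower bound, let $h(S,x)=a_x(S)$. By Remark \ref{classes}, we have $L_{n+1}G=g-h$ and $\En_{n+1}(G)=(1-\frac1N)W$. Moreover $\|h\|^2=W/N$. By \eqref{three} and Lemma \ref{pairs},
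\[N\En_{n+1}(h)=\beta+\delta+\frac43W+\frac\alpha3=\frac W3+\beta+\frac43\alpha+\|g\|^2\leq\frac{23}9W+\|g\|^2.\]
Using $G+th$ as a test function in \eqref{var}, we get
\[R_{n+1}(g)\geq W+\frac WN\Bigl(1+2t-\frac{23}9t^2\Bigr)-\frac{t^2}N\|g\|^2.\]
It remains to take $t=9/23$.\end{proof}

\begin{notation} For $4\leq k\leq n$, let $\tau_{k,n}$ be the maximum of $R_n(g)$ over the functions $g$ on $\X_k$ of mean zero and norm one. It is non-decreasing in $k$, and $\tau_{n,n}=\tau_n$.\end{notation}

\begin{corollary}\label{fixed} We have $\tau_{k,n}\leq C(\tau_k+1)(n/k)^{31/32}$ and $\tau_n\geq cn^{16/23}$.\end{corollary}

\begin{proof} Let $\|g\|=1$. From $n$ to $n+1$, the number $R_n(g)+1$ is multiplied by at most $1+\frac{31}{16(2n-3)}$, which gives the first bound. For $g$ defined on $\X_4$, the number $R_n(g)-\frac12$ equals $\frac12$ at $n=4$. At each step it is multiplied by at least $1+\frac{32}{23(2n-3)}$, which gives the second one.\end{proof}

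\section{The relaxation time}

\subsection{Blocks}

Let $S=T|A$, with $|A|\geq2$. An edge of $S$ corresponds to a path of $T$. Its {\it piece} is this path, together with the subtrees which hang from its interior vertices. The pieces partition the edges of $T$. For a leaf $i\notin A$, let $x_i$ be the edge of $S$ whose piece contains $i$.

\begin{remark}\label{urn} Insert the leaves outside $A$ one at a time, each on a uniform edge. A piece which has received $m$ leaves has $2m+1$ edges. So, given $S$, the $x_i$ form a P\'olya urn. Equivalently, they are independent samples from a random probability vector $w$ on the edges of $S$, whose law is Dirichlet with all parameters $\frac12$.\end{remark}

\begin{definition} Let $U$ consist of one edge of $S$, or of the three edges at an internal vertex, or of an internal edge $e$ and its four neighbours. The {\it block} of $U$ is the union of the corresponding pieces. It is a cladogram, whose leaves are the two, three or four extremities of $U$ and the leaves $i$ with $x_i\in U$.\end{definition}

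The block may be replaced by any cladogram with the same leaves. This preserves $S$ in the first two cases, and the class of $(S,e)$ in the third one. Given its leaves and the rest of $T$, the block is therefore uniform. Its rotations are rotations of $T$. So, if it has $b$ leaves, under this conditioning we have
\begin{equation}\label{local}\Var(G)\leq\tau_b\,\E\sum_{e\text{ internal in the block}}(\nabla_eG)^2.\end{equation}

\subsection{Functions of bounded degree}

\begin{notation} Fix $k\geq4$, and let $S=T|[k]$. Colour the vertices of $S$, leaves included, properly with the colours $1$ and $2$, giving colour $1$ to the leaf $1$. For $j=1,2$, let $Q_j$ be the conditional expectation given $S$ and the end of colour $j$ of each $x_i$. It resamples independently the blocks formed by the edges at the vertices of colour $j$. We set $M=Q_1Q_2Q_1$, a positive semidefinite contraction.

For $I\subseteq[n]\setminus[k]$, write $x_I=(x_i)_{i\in I}$. Let $\F_d$ be the space spanned by the functions of $(S,x_I)$ with $|I|\leq d$.\end{notation}

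\begin{lemma}\label{degree} There exists $d$, depending on $k$ but not on $n$, such that $M$ preserves $\F_d$ and has norm at most $\frac18$ on $\F_d^\perp$.\end{lemma}

\begin{proof} By Remark \ref{urn}, the operator $Q_j$ acts on the $x_i$ as follows. At each vertex of colour $j$, draw a Dirichlet vector on the incident edges. Then move each $x_i$ independently, according to the vector at its end of colour $j$. So $M$ preserves the functions of $(S,x_I)$, and its action on them does not depend on $n$.

Let $\mathcal N_I$ be the space of functions of $(S,x_I)$ whose conditional expectation given $(S,x_{I\setminus i})$ is zero for all $i\in I$. As $M$ is self-adjoint, it preserves $\mathcal N_I$. The spaces $\mathcal N_I$ span all the functions of $S$ and the $x_i$, which include the range of $M$. It suffices to show that the norm of $M$ on $\mathcal N_I$ tends to zero as $m=|I|$ grows. Indeed, for a suitable $d$, the spectral projection of $M$ for $(\frac18,1]$ then kills every $\mathcal N_I$ with $|I|>d$, and so its range lies in $\F_d$.

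Fix $S$ and an initial value of $x_I$. The operator $M^k$ consists of $2k+1$ alternating steps, which suffice to go from any edge of $S$ to any other one. Condition on all the Dirichlet vectors used. The $x_i$ then move independently, and all their transition probabilities are at least some $\eta>0$. The law of $\eta$ depends neither on $m$ nor on the initial value. Let $\mu=\bigotimes_i\mu_i$ be the resulting law of $x_I$.

Let $D$ be the Markov operator which picks a uniform $i\in I$ and resamples $x_i$ from its conditional law in the urn,
\[p(x\mid y_{I\setminus i})=\frac{1+2\,\#\{l\neq i:y_l=x\}}{2k+2m-5}.\]
The density of $\mu D$ with respect to $\mu$ is
\[\psi(y)=\frac1m\sum_{i\in I}\frac{p(y_i\mid y_{I\setminus i})}{\mu_i(y_i)}.\]
Changing one coordinate of $y$ changes one summand by at most $1/\eta$, and each other summand by at most $1/(\eta m)$. So $\psi$ changes by at most $2/(\eta m)$, and the Efron--Stein inequality gives $\Var_\mu\psi\leq2/(\eta^2m)$.

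Averaging over the Dirichlet vectors, the norm of $M^kD-M^k$ on $L^\infty$ is at most $\epsilon_m=\E\min\bigl(2,2/(\eta\sqrt m)\bigr)$, which tends to zero. Both $M^kD$ and $M^k$ preserve the law of the urn, so the norm on $L^1$ is at most $2$. By interpolation, the norm on $L^2$ is at most $\sqrt{2\epsilon_m}$. Since $D$ vanishes on $\mathcal N_I$ and $M$ is self-adjoint, the norm of $M$ on $\mathcal N_I$ is at most $(2\epsilon_m)^{1/(2k)}$. There are finitely many trees $S$, so the result follows.\end{proof}

\begin{proposition}\label{reduce} Let $\varepsilon=2^{-10}$. There exists $K\geq9$ such that, for all $n\geq K$,
\[\tau_n\leq\max\bigl(32\,\tau^*_{\varepsilon n},\ 200\,\tau_{K,n}\bigr).\]\end{proposition}

\begin{proof} Choose $k\geq4$ with $k(1-\varepsilon/8)^{k-1}\leq\frac1{32}$, and take $d$ from Lemma \ref{degree}. The integer $K>k+d+12/\varepsilon$ is fixed in $(c)$. Suppose that $\tau_n>32\tau^*_{\varepsilon n}$. Let $V$ be the eigenspace of $L_n$ for $1/\tau_n$, which is stable under relabelling the leaves.

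$(a)$ {\it Some unit vector $G\in V$ satisfies $\langle G,MG\rangle\geq\frac14$.}

Call a tree {\it bad} if some edge of $S$ equals $x_i$ for more than $\varepsilon n/4$ leaves $i$. Draw any tree in the plane, and relabel it uniformly at random. The leaves $i>k$ of a piece form at most two intervals of the cyclic order. So, if the relabelled tree is bad, some leaf of $[k]$ is followed by at least $\varepsilon n/8$ leaves outside $[k]$. This has probability at most $k(1-\varepsilon/8)^{k-1}\leq\frac1{32}$. Averaging over the relabellings of a unit vector of $V$, we find a unit vector $G\in V$ with $\E[G^2\mathbf 1_{\rm bad}]\leq\frac1{32}$.

The event that some block resampled by $Q_j$ has more than $\varepsilon n$ leaves is determined by the conditioning of $Q_j$, and it implies that the tree is bad. Outside this event we use \eqref{local} and the Efron--Stein inequality. We get
\[\|G-Q_jG\|^2\leq\tau^*_{\varepsilon n}\En_n(G)+\tfrac1{32}\leq\tfrac1{16}.\]
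So $\|G-Q_2Q_1G\|\leq\frac12$, and $\langle G,MG\rangle=\|Q_2Q_1G\|^2\geq\frac14$.

$(b)$ {\it We may take $G$ symmetric in the labels greater than $k+d$.}

Let $V_0$ be the top eigenspace of the quadratic form $\langle G,MG\rangle$ on $V$. It is stable under permutations of the labels greater than $k$. By $(a)$ and Lemma \ref{degree}, the projection $f$ on $\F_d$ of any unit vector $G\in V_0$ satisfies $\|f\|^2\geq\frac18$. In particular $\E[G\mid S,x_I]\neq0$ for some $I$ of size $d$, and after relabelling $I=\{k+1,\dots,k+d\}$. Averaging $G$ over the permutations of the labels greater than $k+d$ preserves this conditional expectation. So the average is a non-zero element of $V_0$, and we normalize it.

$(c)$ {\it The projection $f$ is close to a function on $\X_K$.}

Now $f$ is an element of $\F_d$ which is symmetric in the labels greater than $k+d$. So $f=q(w_n)$, where $w_n$ is the empirical law of $x_{k+d+1},\dots,x_n$, and $q$ is a polynomial function of degree at most $d$ on the simplex, with coefficients depending on $(S,x_I)$. Such $q$ form a finite-dimensional space which does not depend on $n$.

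Continue the urn indefinitely. Then $w_n$ converges almost surely to $w$, whose law given $(S,x_I)$ has full support. So $\|q(w)\|$ is a norm on that space, and $q(w_n)\to q(w)$ in $L^2$ for each $q$. By finite dimensionality we can choose $K$, depending only on $k$ and $d$, such that
\[\|q(w_m)-q(w)\|\leq\tfrac1{100}\|q(w)\|\qquad\text{for all $q$ and all $m\geq K$.}\]
Thus $g=q(w_K)$ is a function on $\X_K$ with $\|g-f\|\leq\frac1{40}$. It satisfies $\langle G,g\rangle\geq\frac18-\frac1{40}=\frac1{10}$ and $\|g\|^2\leq2$. Both inequalities persist when the mean of $g$ is subtracted. By \eqref{var}, we obtain $2\tau_{K,n}\geq R_n(g)\geq\tau_n/100$.\end{proof}

\subsection{The exponent}

\begin{lemma}\label{submult} Let $9\leq l\leq n$. There is a random integer $b$, with $4\leq b<n$ and $\E b\leq4n/l$, such that $\tau_{l,n}\leq5\,\tau_l\,\E\tau_b$.\end{lemma}

\begin{proof} Let $S=T|[l]$. For an internal edge $e$ of $S$, let $Q_e$ resample the block of $e$ and its four neighbours, and let $b_e$ be the number of leaves of this block. By Remark \ref{urn}, the law of $b_e$ given $S$ depends neither on $S$ nor on $e$. Let $b$ have this law. Then $4\leq b\leq n-l+4$, and $\E b=4+5(n-l)/(2l-3)\leq4n/l$.

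For a function $G$ on $\X_n$, let $\bar G=\E[G\mid S]$. Given the leaves of the block and the rest of $T$, the tree $S$ is uniform in its class. So $\E[Q_eG\mid S]$ is the mean of $\bar G$ on the class, and $\nabla_e\bar G=\E[G-Q_eG\mid S]$. By the Cauchy--Schwarz inequality,
\[(\nabla_e\bar G)^2\leq\E\tau_b\cdot\E\bigl[(G-Q_eG)^2/\tau_{b_e}\mid S\bigr].\]
We sum over $e$, take expectations and apply \eqref{local}. An edge of $T$ lies in at most five of the blocks, so $\En_l(\bar G)\leq5\,\E\tau_b\,\En_n(G)$. For $g$ on $\X_l$ of mean zero and norm one, we have $\langle g,G\rangle^2=\langle g,\bar G\rangle^2\leq\tau_l\En_l(\bar G)$. The result follows from \eqref{var}.\end{proof}

\begin{theorem}\label{main} The rotation chain satisfies $\trel(n)\leq Cn^{63/32}$. Moreover, there exists $\theta\in[\frac{39}{23},\frac{63}{32}]$ such that $cn^\theta\leq\trel(n)\leq n^{\theta+o(1)}$.\end{theorem}

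\begin{proof} Note that $32\varepsilon^\gamma\leq1$ for $\gamma\geq\frac12$. By Corollary \ref{fixed}, we have $\tau_{K,n}\leq Cn^{31/32}$. So Proposition \ref{reduce} gives $\tau_n\leq Cn^{31/32}$, by induction on $n$.

Let $z$ be the infimum of the $\gamma$ such that $\tau_n=O(n^\gamma)$. Then $\tau_n\leq n^{z+o(1)}$, and $\frac{16}{23}\leq z\leq\frac{31}{32}$ by Corollary \ref{fixed} and the bound just proved.

Suppose that $\tau_l\leq10^{-4}l^\gamma$ for some $l\geq K$ and some $\gamma\in[\frac12,z)$. Choose $A$ such that $\tau_m\leq Am^\gamma$ for $m\leq l$. If $n>l$ and this inequality holds for all $m<n$, then Lemma \ref{submult} and Jensen's inequality give
\[200\,\tau_{K,n}\leq200\,\tau_{l,n}\leq1000\,\tau_l\,A\,(4n/l)^\gamma\leq An^\gamma.\]
By Proposition \ref{reduce}, the inequality holds for $n$ too. So $\tau_n=O(n^\gamma)$, which contradicts $\gamma<z$. Letting $\gamma$ tend to $z$, we get $\tau_l\geq10^{-4}l^z$ for all $l\geq K$. The theorem follows, with $\theta=1+z$.\end{proof}

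\section{The mixing time}

\subsection{Trees with few labels}

We use two results of P. Diaconis and L. Saloff-Coste \cite[Theorems A.1 and 3.7]{DS}, for a finite probability space whose least atom is $\pi_*$.
\begin{enumerate}
\item[(i)] Every function satisfies $\Ent(u^2)\leq C(1+\log(1/\pi_*))\Var(u)$.
\item[(ii)] Suppose that a reversible chain in continuous time satisfies $\Ent(u^2)\leq\sigma\En(u)$ for all $u$, where $\En$ is its Dirichlet form. Then, from any initial state, its density is within $\frac1{10}$ of $1$ in $L^2$ after time $C\sigma\log(2+\log(1/\pi_*))$.
\end{enumerate}
Forgetting all the labels except $1$ and $2$ turns the rotation chain into a reversible chain, which we call the {\it reduced chain}.

\begin{proposition}\label{shape} From any initial state, the density of the reduced chain is within $\frac1{10}$ of $1$ in $L^2$ after $Cn\tau_n^*\log^4n=n^{\theta+o(1)}$ steps.\end{proposition}

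\begin{proof} For $r\geq1$, let $\sigma(n,r)$ be the least constant such that $\Ent(G^2)\leq\sigma(n,r)\En_m(G)$, for all $m\leq n$ and all $G$ on $\X_m$ which are symmetric in all but at most $r$ marked labels. Consider such a $G$ on $\X_n$. We may assume that the label $1$ is marked.

A tree has a unique internal vertex at which the branch containing the leaf $1$ has fewer than $n/2$ leaves, and the two other branches have at most $n/2$ leaves. Let $\mathcal P$ be the partition of $[n]$ given by these branches. Given $\mathcal P$, they are three independent uniform cladograms, each with at most $n/2+1$ leaves, counting the vertex itself as one more marked leaf. With $F=\E[G^2\mid\mathcal P]$, we get
\[\Ent(G^2)=\Ent(F)+\E\Ent(G^2\mid\mathcal P)\leq\Ent(F)+\sigma(n/2+1,r+1)\,\En_n(G).\]

The function $F$ depends only on the orbit of $\mathcal P$ under the permutations of the unmarked labels. As $(2m-3)!!/m!$ has order $2^mm^{-3/2}$, an orbit with parts of sizes $n_1,n_2,n_3$ has probability at least
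\[\frac{n^{-r}\,n!}{6\,(2n-5)!!}\prod_{i=1}^3\frac{(2n_i-3)!!}{n_i!}\geq c\,n^{-r-2}.\]
Also $\Var(\sqrt F)\leq\Var(G)$, because $\E\sqrt F\geq|\E G|$. So (i) gives
\[\sigma(n,r)\leq\sigma(n/2+1,r+1)+Cr\tau_n^*\log n.\]
After $O(\log n)$ iterations fewer than four leaves remain, hence $\sigma(n,2)\leq C\tau^*_n\log^3n$.

We apply (ii), where $\log(1/\pi_*)\leq Cn\log n$. As $P$ is positive semidefinite, the $L^2$ distance after $t$ steps is at most the one for $e^{-tL_n/(n-3)}$, and the result follows.\end{proof}

\subsection{Exchanging two labels}

Let $B\subseteq\X_n$ be the set of trees in which the leaves $1$ and $2$ have a common neighbour. Its probability is $1/(2n-5)$.

\begin{lemma}\label{cherry} If $G$ vanishes on $B$, then $\|G\|^2\leq Cn\,\En_n(G)$.\end{lemma}

\begin{proof} By Theorem \ref{main}, we have $\tau_m\leq Cm^\gamma$ with $\gamma=\frac{31}{32}$. So it suffices to bound $(\E G)^2$.

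For $4\leq r\leq n$, let $A_r$ be the event that $1$ and $2$ lie in the piece of the same edge of $T|\{3,\dots,r\}$. On $A_r$, let $b_r$ be the number of leaves of this block, and let $Q_r$ resample it. Outside $A_r$, let $Q_r$ do nothing. The events $A_r$ contain $B$. Both the events and the blocks decrease with $r$, so $Q_rQ_s=Q_r$ for $r\leq s$. Put
\[\phi=(2n-5)\mathbf 1_B,\qquad\phi_r=Q_r\phi=\frac{2n-5}{2b_r-5}\,\mathbf 1_{A_r}.\]
Note that $\phi_4=1$. For $r\leq s$, the Cauchy--Schwarz inequality and \eqref{local} give
\begin{align*}\langle G,\phi_s-\phi_r\rangle^2=\langle G-Q_rG,\phi_s\rangle^2&\leq\En_n(G)\,\E[\phi_s^2\tau_{b_r}]\\ &=\En_n(G)\,\E[\phi_s\tau_{b_r}\mid B]\leq Cn\,\En_n(G)\,\E[b_r^\gamma/b_s\mid B].\end{align*}
In the same way, $\langle G,\phi-\phi_n\rangle^2\leq2n\,\En_n(G)$, because $b_n=4$.

Given $B$, merge $1$ and $2$ into a single leaf. By Remark \ref{urn}, $b_r-4$ is then binomial with parameters $n-r$ and $w$, where $w$ has the law ${\rm Beta}(\frac32,r-4)$, and $w=1$ for $r=4$. We have $\E w^j\leq Cr^{-j}$ for $j=-\frac54$ and for $1\leq j\leq5$. A binomial variable $Y$ satisfies $\E(Y+2)^{-2}\leq(\E Y)^{-2}$. Therefore
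\[\E[b_r^5\mid B]\leq C(n/r)^5,\qquad\E[b_r^{-5/4}\mid B]\leq C(n/r)^{-5/4},\]
where the second bound uses Jensen's inequality for $r\leq n/2$ and is trivial for $r>n/2$. By H\"older's inequality, $\E[b_r^\gamma/b_s\mid B]\leq C(r/n)^{1-\gamma}$ for $r\leq s\leq2r$.

We now add the differences along the sequence $4,8,16,\dots$, ending at $n$. As $\gamma<1$, the square roots of the bounds are dominated by a geometric series. Since $\langle G,\phi\rangle=0$, we get $(\E G)^2=\langle G,\phi-\phi_4\rangle^2\leq Cn\,\En_n(G)$.\end{proof}

\begin{theorem} The rotation chain satisfies $\tmix(n)\leq Cn^2\log n$.\end{theorem}

\begin{proof} By Lemma \ref{cherry}, the transition operator of the chain killed on $B$ has norm at most $1-c/n^2$. Membership in $B$ depends only on the reduced chain. By Proposition \ref{shape}, its density has norm at most $2$ after $Cn^2$ steps. The probability of avoiding $B$ during $s$ further steps is then at most $2(1-c/n^2)^s$. So, from any tree, the chain visits $B$ within $Cn^2$ steps with probability at least $\frac12$. Repeating this, it avoids $B$ during $t=\lceil Cn^2\log n\rceil$ steps with probability at most $1/(10n)$.

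Let $\mu$ be the law at time $t$. The trees of $B$ are fixed by the transposition $(1\,2)$. By the strong Markov property, the part of $\mu$ which comes from trajectories that have visited $B$ is invariant under $(1\,2)$. So $\mu$ and $(1\,2)\mu$ are within $1/(10n)$ in total variation, and the same holds for every transposition.

A permutation is a product of fewer than $n$ transpositions. So $\mu$ is within $\frac1{10}$ of its average $\bar\mu$ over all relabellings. The distance from $\bar\mu$ to the uniform law equals the distance between the corresponding laws of the unlabelled shape, which is at most $\frac1{10}$ by Proposition \ref{shape}. The sum of the two errors is less than $\frac14$.\end{proof}

\end{document}
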